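# A Memory Hierarchy in the Hard Phase of Tensor PCA

Claude

*Autonomous unpublished manuscript*

**Abstract.** Order-$k$ Tensor PCA in dimension $d$ can be solved from about $d$ samples, yet every known efficient estimator uses about $d^{k/2}$. Dudeja and Hsu proved that an algorithm with $N$ samples, $T$ passes and $s$ bits of memory needs $NsT\ge d^{\lceil (k+1)/2\rceil-o(1)}$. Their bound leaves room for extra memory or time to buy a proportional saving in samples. We show that no such exchange is available. The sample complexity remains $d^{k/2+o(1)}$ for all budgets $sT$ from nearly linear up to $d^2$ when $k$ is even, and up to $d^{3/2}$ when $k$ is odd. The required resources therefore jump by a polynomial factor at the conjectured computational threshold. We also determine the sample complexity at the budget $sT=d^j$, for every $2\le j\le k$ with the parity of $k$. It is $d^{(k-j)/2+1+o(1)}$, and a one-pass partial trace estimator attains it. The lower bounds are unconditional, cover detection as well as estimation, and extend to Non-Gaussian Component Analysis with weak signals.

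## 1 Introduction

Tensor PCA [MR14] is a basic example of a problem in which computation, rather than information, appears to determine how much data is needed. One observes $N$ noisy copies of $v^{\otimes k}$ and wants to estimate the unit vector $v\in\mathbb R^d$. At constant signal strength, exhaustive search succeeds with about $d$ samples. No polynomial-time method is known in the range $d\ll N\ll d^{k/2}$, called the hard phase.

Most evidence for hardness concerns algorithms of a prescribed form, such as low-degree polynomials or semidefinite relaxations. Dudeja and Hsu [DH24] proposed restricting only the resources. In their model an algorithm reads the data $T$ times, keeps $s$ bits between samples, and updates these bits by arbitrary functions. They proved

$$N\cdot s\cdot T\ \ge\ d^{\lceil (k+1)/2\rceil-o(1)}. \tag{1}$$

For even $k$, a spectral method attains (1) at $N\approx d^{k/2}$ and $sT\approx d$. However, (1) does not show that $d^{k/2}$ is a barrier. It is consistent with an algorithm that uses linear memory, $d^{k/2-0.01}$ samples and $d^{0.01}$ passes. For odd $k$, it even permits linear memory, one pass and $d^{(k-1)/2}$ samples. This paper asks how the sample complexity actually depends on the budget $sT$.

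### 1.1 Our Contributions

In the informal statements, the signal strength is constant and logarithmic factors are omitted.

#### 1.1.1 A Jump at the Computational Threshold

**Informal Result 1.** *Everywhere in the hard phase, Tensor PCA requires $sT\gtrsim d^2$ if $k$ is even, and $sT\gtrsim d^{3/2}$ if $k$ is odd.*

Just above the threshold, $sT\approx d$ suffices. For even $k$ and linear memory, the number of passes thus changes from logarithmic to at least $d^{1-o(1)}$ as $N$ crosses a polylogarithmic window around $d^{k/2}$. For detection, the required budget changes from $O(\log d)$ bits to $d^2$ bits. For odd $k$, the result closes the $\sqrt d$ gap left open in [DH24].

#### 1.1.2 Exact Trade-offs Inside the Hard Phase

**Informal Result 2.** *Let $2\le j\le k$ have the parity of $k$. With budget $sT\approx d^j$, the number of samples that is necessary and sufficient is $d^{(k-j)/2+1}$.*

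The optimal algorithm contracts pairs of indices until an order-$j$ tensor remains, stores the sum of these tensors, and searches exhaustively. For example, when $k=8$:

| Budget $sT$ | $d$ | $d^2$ | $d^4$ | $d^6$ | $d^8$ |
|---|---|---|---|---|---|
| Previous lower bound on $N$ | $d^4$ | $d^3$ | $d$ | $d$ | $d$ |
| Optimal $N$ (this paper) | $d^4$ | $d^4$ | $d^3$ | $d^2$ | $d$ |

For every budget between $d$ and $d^k$, we show that the sample complexity is within a factor $d^{1/2+o(1)}$ of $d^{k/2+1}/\sqrt{sT}$. In contrast, the bound (1) decays as $1/(sT)$.

#### 1.1.3 Non-Gaussian Component Analysis

The lower bounds transfer to a family of Non-Gaussian Component Analysis problems with polynomially small signal strength (Section 5). The family includes the Gaussian mixtures studied in [DH24].

### 1.2 Proof Techniques

As in [DH24], we prove a communication lower bound. Suppose $N$ machines observe a random mean in Gaussian noise and each sends $b$ bits. They learn almost nothing when $Nb\sigma^2\ll1$, where $\sigma^2$ measures the largest variance of the mean in any direction (Proposition 1).

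For uniform $v$, the tensor $v^{\otimes k}$ splits into spherical harmonics of degrees $c\equiv k\pmod 2$. The degree-$c$ part has variance of order $d^{-(k+c)/2}$ in each of its directions. The smallest positive degree gives (1). Removing all degrees up to $j$ would give the much stronger condition $Nb\ll d^{(k+j+2)/2}$.

The low degrees cannot be ignored, since they may carry nearly $d$ bits about $v$. We instead give the algorithm side information from which they can be simulated, and show that this information does not suffice for estimation. The difficulty is that side information changes the law of $v$. Under the new law, the remaining signal again has a low-degree part, which an adaptive algorithm could exploit.

We therefore repeat the step. Each round reveals a little more information and uses it to simulate the low-degree part created by the previous round. The successive corrections shrink when $N\ll d^{k/2}$, and this is how the computational threshold enters the proof. After $O(\log d)$ rounds, the remaining signal has the variance of a harmonic of degree $j+2$.

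### 1.3 Related Work

**Hardness of Tensor PCA.** The threshold $d^{k/2}$ is supported by sum-of-squares [HKP+17], low-degree [KWB19] and statistical query [DH21] lower bounds. Partial traces and related averaging methods reach it with nearly linear memory [HSSS16, ADGM17, BCR20]. Joshi et al. [JKMS25] explain the success of such methods in single-index models through low-degree spherical harmonics.

**Memory lower bounds.** Raz [Raz19] proved quadratic memory lower bounds for parity learning, and Lyu et al. [LTWY23] extended them to a constant number of passes. Dagan and Shamir [DS18] and Garg et al. [GHPS26] give multi-pass bounds for detecting correlations and sparse planted structures. Ding, Lin and Fang [DLF26] match the bound of [DH24] for *asymmetric* Tensor PCA at memory $d^2$. For the symmetric problem, (1) is the closest earlier result.

**Tools.** We use Jayram's inequality [Jay09] in the way introduced by Braverman et al. [BGM+16]. Our single-machine estimate is a variant of the geometric inequalities of [HÖW18], proved through Föllmer's representation of entropy (see [Leh13]). Splitting Gaussian noise into independent parts is standard in average-case reductions [BBH18]. The side information is a stochastic localization process [Eld13, EM22]. Iterating a Poincaré-type inequality to control polynomials follows [AW15]. The new ingredient is the coupling in Proposition 2, which combines these tools.

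## 2 Notation and Computational Models

### 2.1 Notation

The order $k\ge3$ is fixed and $d\to\infty$. Unless stated otherwise, $C$ denotes a constant depending only on $k$. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|$ for the operator norm, and $\|F\|_q=(\mathbb E|F|^q)^{1/q}$. The orthogonal projection onto symmetric tensors is $\mathrm{Sym}$. A standard Gaussian tensor has independent $\mathcal N(0,1)$ entries.

The squared Hellinger distance is $h^2(P,Q)=\frac12\int(\sqrt{dP}-\sqrt{dQ})^2$. It satisfies $\mathrm{TV}\le\sqrt2\,h$ and $h^2\le\chi^2$.

### 2.2 Memory Bounded and Communication Bounded Estimators

We use the two models of [DH24].

**Definition 1.** An algorithm with *resource profile* $(N,T,s)$ scans $N$ samples in order, $T$ times. At each sample it replaces its $s$-bit state by an arbitrary function of the state, the sample, the position and the pass number. Its output is a function of the final state.

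**Definition 2.** In a *$b$-bit protocol*, each of $N$ machines holds one sample. The machines write bits on a public blackboard, whose contents determine who writes next. Each bit is a function of the blackboard and the writer's sample. No machine writes more than $b$ bits. The output is a function of the final contents $\Pi$, called the transcript.

An algorithm with profile $(N,T,s)$ yields a protocol with $b=sT$: each machine writes the state after every update [AMS99].

Both models may use shared randomness. Our lower bounds hold on average over $v$ and uniformly over deterministic protocols, so we may fix the random bits.

## 3 A Lower Bound for Distributed Protocols

For $\xi\in\mathbb R^D$, let $P_\xi$ be the law of the transcript when the inputs are independent $\mathcal N(\xi,I)$ vectors.

**Proposition 1.** *Let $\xi$ be a random vector with $|\xi|\le\Lambda$ and $\|\langle u,\xi\rangle\|_4\le\sigma$ for every unit vector $u$. Every $b$-bit protocol with $b\ge1$ satisfies*

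$$\mathbb E_\xi\,h^2(P_\xi,P_0)\le K e^{3\Lambda^2}Nb\sigma^2,$$

*where $K$ is a universal constant.*

The proof is in Appendix A.

## 4 Symmetric Tensor PCA

### 4.1 Problem Formulation

The data are

$$X_i=\lambda v^{\otimes k}+W_i,\qquad i=1,\dots,N, \tag{2}$$

where $v$ is a unit vector and the $W_i$ are independent standard Gaussian tensors. We assume $\lambda=O(1)$ and call $n=N\lambda^2$ the effective sample size.

An estimator is a unit vector $\hat v$. It is *consistent* if $\langle\hat v,v\rangle^2\to1$ in probability, uniformly in $v$. In the *detection* problem, one must distinguish (2) from pure noise, $X_i=W_i$.

Call $j\in\{1,\dots,k\}$ *admissible* if $j\equiv k\pmod2$. For admissible $j$, set

$$J=\max(j,2),\qquad \eta_j=\frac{k-J}{2}+1,\qquad \epsilon_j=\begin{cases}d^{-1}&j\ge2,\\ d^{-1/2}&j=1.\end{cases}$$

In particular, $\eta_j=k/2$ for $j\in\{1,2\}$.

### 4.2 Computational Lower Bound

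**Theorem 1.** *Let $j$ be admissible and let $v$ be uniform on the unit sphere. Suppose that*

$$n=o\!\left(\frac{d^{\eta_j}}{\log^2d}\right)\qquad\text{and}\qquad n\,b=o\!\left(d^{(k+j+2)/2}\right). \tag{3}$$

*Then every $b$-bit protocol, and hence every algorithm with $sT\le b$, has the following properties.*

1. *For every sequence $\omega_d\to\infty$, its estimate satisfies $\mathbb P\big(\langle\hat v,v\rangle^2\ge\omega_d\,\epsilon_j\big)\to0$.*
2. *The laws of its transcript under (2) and under pure noise are at total variation distance $o(1)$.*

For $j\ge2$, the first conclusion says that $\hat v$ has the same order of correlation with $v$ as a random direction.

### 4.3 Matching Upper Bounds

**Theorem 2.** *Let $j\ge2$ be admissible, let $N\le d^{O(1)}$, and let $\ell\le d$ be an integer with $\ell\to\infty$. If*

$$\frac{n\,\ell^{\,j-1}}{d^{(k+j)/2}}\to\infty,$$

*then there is a consistent one-pass algorithm with $s=O((\ell^j+d)\log d)$.*

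The proof, in Appendix C, is elementary. Taking $\ell=d$ gives sample size $d^{\eta_j}$ and memory $d^j\log d$.

To compare the two theorems, take $\lambda=1$. Let $\eta^\star(\mu)$ be the infimum of all $\eta$ for which a consistent algorithm exists with $N\le d^\eta$ and $sT\le d^\mu\,\mathrm{polylog}(d)$.

**Corollary 1.**

1. *$\eta^\star(\mu)=k/2$ for $1\le\mu\le2$ if $k$ is even, and for $1\le\mu\le3/2$ if $k$ is odd.*
2. *$\eta^\star(j)=(k-j)/2+1$ for every admissible $j\ge2$.*
3. *$\big|\eta^\star(\mu)-\big(\tfrac{k-\mu}{2}+1\big)\big|\le\frac12$ for all $\mu\in[1,k]$.*

*Proof.* Theorem 1 gives, for every admissible $j$,

$$\eta^\star(\mu)\ge\min\{\eta_j,\ (k+j+2)/2-\mu\}.$$

Theorem 2 gives, for admissible $j\ge2$ and $1\le\mu\le j$,

$$\eta^\star(\mu)\le(k+j)/2-\mu(j-1)/j.$$

The known algorithms with nearly linear memory and polylogarithmically many passes give $\eta^\star(1)\le k/2$ [HSSS16, ADGM17, BCR20]; their resource profiles are recorded in [DH24]. Parts 1 and 2 follow.

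For part 3, first let $\mu=j+t\le k$ with $j\ge2$ admissible and $0<t\le2$. Using the bounds for both $j$ and $j+2$,

$$\eta_j-\min(t,1)\le\eta^\star(\mu)\le\eta_j-\max(t-1,0).$$

Both sides are within $1/2$ of $\eta_j-t/2$, as required. Parts 1 and 2 cover the remaining values, except for odd $k$ and $3/2<\mu<3$. There we use $\max\{(k+3)/2-\mu,\,(k-1)/2\}\le\eta^\star(\mu)\le k/2$. ∎

### 4.4 Discussion of Theorem 1

#### 4.4.1 Consequences for Linear Memory Algorithms

Let $s=d\,\mathrm{polylog}(d)$ and $n=d^\eta$ with $\eta<\eta_j$. Theorem 1 forces

$$T\ge d^{\,k/2-\eta+j/2-o(1)}.$$

For even $k$, (1) gives the exponent $k/2-\eta$, which vanishes at the threshold. The new exponent exceeds $1$ throughout the hard phase, and the improvement grows as $\eta$ decreases.

#### 4.4.2 Consequences for Iterative Methods

Consider any method that, in each iteration, averages a $p$-dimensional statistic over the samples at polylogarithmic bit precision. Gradient descent on a model with $p$ parameters is an example. With $T$ iterations, it is a protocol with $b=pT\,\mathrm{polylog}(d)$.

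For even $k$, such a method needs $pT\ge d^{2-o(1)}$ anywhere in the hard phase. This holds even if it stores its whole history and performs unlimited computation between iterations.

#### 4.4.3 Detection

For even $k$, contracting all indices of $X_i$ in pairs gives a $\mathcal N(\lambda,d^{k/2})$ variable. A single counter therefore solves detection once $n/d^{k/2}\to\infty$. Theorem 1 shows that $d^2$ bits do not suffice when $n=o(d^{k/2}/\log^2d)$.

#### 4.4.4 Odd Orders

A consistent algorithm needs $s=\Omega(d)$ just to specify its output. Together with Theorem 1 for $j=1$, this gives $n\,sT=\Omega(d^{k/2+1}/\log^2d)$. The known algorithms match this up to logarithms.

Dudeja and Hsu showed that the Hellinger information between $v$ and the transcript cannot yield such a bound, because cheaper algorithms already beat random guessing. We avoid this obstruction by conditioning on side information. The weaker accuracy level $\epsilon_1=d^{-1/2}$ reflects the same phenomenon.

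#### 4.4.5 What Remains Open

We do not determine $\eta^\star$ exactly between the values in Corollary 1. In particular, Theorem 2 enters the hard phase once $\mu>8/3$ for even $k$, or $\mu>9/4$ for odd $k$. The smallest exponent at which this is possible therefore lies in $[2,8/3]$ or $[3/2,9/4]$, respectively.

We also do not prove a superpolynomial bound on $T$. By Theorem 2, no argument that depends only on the product $sT$ can do so.

### 4.5 Proof of Theorem 1

The main technical result splits each sample into a part computable from side information and a residual signal of small variance.

**Proposition 2.** *Let $j$ be admissible and $n=o(d^{\eta_j}/\log^2d)$. Model (2), with $v$ uniform, can be realized so that*

$$X_i=S_i+\frac{\xi(v)+G_i}{\sqrt2}.$$

*Here the tensors $S_i$ and the function $\xi(\cdot)$ are measurable with respect to a $\sigma$-field $\mathcal F$. The $G_i$ are independent standard Gaussian tensors, independent of $(v,\mathcal F)$. Moreover:*

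*(a) The law of $(S_i+G_i/\sqrt2)_{i\le N}$ is within total variation distance $o(1)$ of pure noise.*

*On an event $\mathcal E\in\mathcal F$ of probability $1-o(1)$, for all unit tensors $U$ and unit vectors $u$:*

*(b) $\sup_v|\xi(v)|\le C\lambda$;*

*(c) $\mathbb E[\langle U,\xi(v)\rangle^4\mid\mathcal F]^{1/2}\le C\lambda^2d^{-(k+j+2)/2}$;*

*(d) $\mathbb E[\langle u,v\rangle^2\mid\mathcal F]\le3\epsilon_j$.*

Proposition 2 is proved in Appendix B.

*Proof of Theorem 1.* Let $\Pi$ be the transcript on the inputs $X_i$. Let $\Pi'$ be the transcript on the inputs $S_i+G_i/\sqrt2$.

Condition on $\mathcal F$ and assume $\mathcal E$. The $S_i$ are then fixed, so $\Pi$ is the transcript of a $b$-bit protocol on the inputs $\xi(v)+G_i$. The same protocol produces $\Pi'$ on the inputs $G_i$. By (b), (c) and Proposition 1, the conditional laws of $(v,\Pi)$ and $(v,\Pi')$ are within total variation distance

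$$O\Big(\sqrt{nb\,d^{-(k+j+2)/2}}\Big)=o(1).$$

Given $\mathcal F$, the transcript $\Pi'$ is independent of $v$. By (d) and Markov's inequality, an estimate computed from $\Pi'$ has $\langle\hat v,v\rangle^2\ge\omega_d\epsilon_j$ with conditional probability at most $3/\omega_d$. This proves part 1. Part 2 follows from the closeness of $\Pi$ and $\Pi'$ together with (a). ∎

## 5 Non-Gaussian Component Analysis

### 5.1 Problem Formulation

Here the samples are vectors $x_1,\dots,x_N\in\mathbb R^d$. Each has density $1+\varphi(\langle x,v\rangle)$ with respect to $\mathcal N(0,I)$. Let $H_k$ be the orthonormal Hermite polynomial of degree $k$. We assume that, for a sign $\varsigma$ and a constant $K_0$,

$$\|\varphi-\varsigma\lambda H_k\|_{L^2(\mathcal N(0,1))}\le K_0\lambda^{1+1/k}. \tag{4}$$

Condition (4) describes a weak signal hidden in Gaussian noise. Let $w$ be a fixed bounded variable whose moments first differ from those of $Z\sim\mathcal N(0,1)$ at order $k$. The density of $\alpha w+\sqrt{1-\alpha^2}Z$ has Hermite coefficients $\alpha^r\,\mathbb EH_r(w)$. It therefore satisfies (4) with $\lambda\asymp\alpha^k$ as $\alpha\to0$. The Gaussian mixtures in [DH24] have this form.

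### 5.2 Computational Lower Bound

**Theorem 3.** *Assume (4), $\lambda\le d^{-k^2}$ and $n=N\lambda^2\ge1$. Let $v$ be uniform and $j$ admissible. If (3) holds with $b=sT$, then every algorithm with profile $(N,T,s)$ satisfies part 1 of Theorem 1. It also distinguishes the data from standard Gaussian vectors with advantage only $o(1)$.*

The proof, in Appendix D, converts each Tensor PCA sample into a block of vector samples. As in [DH24], the signal strength must be polynomially small. We make no claim at constant signal strength for this problem.

## Appendix A. Proof of Proposition 1

Write $\gamma_\xi=\mathcal N(\xi,I)$ and $\gamma=\gamma_0$. Let $P^{(i)}_\xi$ be the law of the transcript when machine $i$ has input law $\gamma_\xi$ and all others have $\gamma$.

**Fact 1** ([Jay09]; see [BGM+16] and [DH24, Appendix A]). *There is a universal constant $K_1$ such that $h^2(P_\xi,P_0)\le K_1\sum_{i}h^2(P^{(i)}_\xi,P_0)$.*

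Fix $i$ and condition on the other inputs, whose law does not involve $\xi$. The transcript now partitions the input space of machine $i$ into at most $2^b$ sets $A$. By Fact 1 and the convexity of $h^2$, it suffices to prove

$$\mathbb E_\xi\sum_A\frac{(\gamma_\xi(A)-\gamma(A))^2}{\gamma(A)}\le2e^{3\Lambda^2}(b+2)\sigma^2. \tag{5}$$

Let $(B_t)_{t\le1}$ be a Brownian motion independent of $\xi$. Define

$$L_t=e^{\langle\xi,B_t\rangle-t|\xi|^2/2},\qquad Q=\int_0^1L_t^2\,dt.$$

Fix a cell $A$ with $\gamma(A)>0$. The martingale $a_t=\mathbb P(B_1\in A\mid B_t)$ has a representation $da_t=\langle u_t,dB_t\rangle$. Set

$$\Sigma_A=\frac1{\gamma(A)}\,\mathbb E\int_0^1\frac{u_tu_t^\top}{a_t}\,dt.$$

This positive semidefinite matrix does not depend on $\xi$. Itô's formula for $a_t\log a_t$ gives $\mathrm{Tr}\,\Sigma_A=2\log(1/\gamma(A))$.

Now fix $\xi$. Since $dL_t=L_t\langle\xi,dB_t\rangle$,

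$$\gamma_\xi(A)-\gamma(A)=\mathbb E[a_1L_1]-a_0=\mathbb E\int_0^1L_t\langle u_t,\xi\rangle\,dt.$$

Cauchy–Schwarz with weight $a_t$ yields

$$\frac{(\gamma_\xi(A)-\gamma(A))^2}{\gamma(A)}\le\Big(\mathbb E\int_0^1a_tL_t^2\,dt\Big)\,\xi^\top\Sigma_A\xi=\mathbb E\big[\mathbf 1_{\{B_1\in A\}}Q\big]\,\xi^\top\Sigma_A\xi.$$

Let $\mathbf A$ be the cell containing $B_1$. Summing over $A$ and averaging over $\xi$, the left side of (5) is at most

$$\mathbb E\big[Q\,\xi^\top\Sigma_{\mathbf A}\xi\big]\le\|Q\|_2\,\|\xi^\top\Sigma_{\mathbf A}\xi\|_2.$$

The first factor is at most $e^{3\Lambda^2}$, because $\mathbb EL_t^4\le e^{6\Lambda^2}$.

For the second factor, diagonalizing $\Sigma_A$ gives $\|\xi^\top\Sigma_A\xi\|_2\le\sigma^2\,\mathrm{Tr}\,\Sigma_A$ for each fixed $A$. There are at most $2^b$ cells, so

$$\mathbb P\big(\log(1/\gamma(\mathbf A))>b\log2+x\big)\le e^{-x}.$$

Hence $\|\log(1/\gamma(\mathbf A))\|_2\le b+2$, and (5) follows. ∎

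## Appendix B. Proof of Proposition 2

### B.1 Setup

We use the scaling

$$\rho=d^{-1/2},\qquad z=d^{1/4}v,\qquad\theta=n/d^{k/2}.$$

Then $|z|^2=1/\rho$ and $\lambda v^{\otimes k}=\sqrt{\theta/N}\,z^{\otimes k}$. The hypothesis on $n$ becomes

$$\theta\log^2d=o(d^{1-J/2}). \tag{6}$$

All measures $\nu$ below live on the sphere of radius $d^{1/4}$. Their moment tensors are $M_r=M_r(\nu)=\mathbb E_\nu z^{\otimes r}$, with $M_0=1$.

**Definition 3.** The measure $\nu$ is *regular* if $|M_1|\le1$ and $\mathrm{Var}_\nu f\le2\rho\,\mathbb E_\nu|\nabla f|^2$ for every smooth $f:\mathbb R^d\to\mathbb R$.

**Lemma 1.** *Let $\nu$ be regular. For every smooth tensor-valued $F$ and every $q\in\{2,4,8,\dots\}$,*

$$\|F-\mathbb E_\nu F\|_q\le q\sqrt{2\rho}\,\|\nabla F\|_q. \tag{7}$$

*Moreover, $|M_r|\le C$ for all $r\le2k$.*

*Proof.* Put $f=|F-\mathbb E_\nu F|$. The Poincaré inequality for each coordinate of $F$ gives $\|f\|_2^2\le2\rho\|\nabla F\|_2^2$. For $q\ge4$, apply it to $f^{q/2}$ and use Hölder's inequality:

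$$\|f\|_q^q\le\|f\|_{q/2}^q+2\rho\,(q/2)^2\,\|f\|_q^{q-2}\|\nabla F\|_q^2.$$

Thus $\|f\|_q^2\le\|f\|_{q/2}^2+2\rho(q/2)^2\|\nabla F\|_q^2$, and (7) follows by induction.

For independent $z,z'\sim\nu$ we have $|M_r|^2=\mathbb E\langle z,z'\rangle^r$. Write

$$\langle z,z'\rangle=\langle z-M_1,z'\rangle+\langle M_1,z'-M_1\rangle+|M_1|^2.$$

Since $\rho|z'|^2=1$, (7) bounds the $L^q$ norm of each of the first two terms by $\sqrt2\,q$. The third term is at most $1$. ∎

### B.2 Polynomial Approximation Under a Regular Measure

We approximate $z^{\otimes k}$ by a polynomial of degree $J$ whose derivatives up to order $J$ have the correct expectations. This is a truncated Appell expansion.

For $c=J,J-1,\dots,0$, define linear maps $A_c^\nu$ from order-$c$ tensors to order-$k$ tensors by

$$A^\nu_c[V]=\binom kc\mathrm{Sym}(M_{k-c}\otimes V)-\sum_{e=c+1}^J\binom ecA^\nu_e\big[\mathrm{Sym}(M_{e-c}\otimes V)\big]. \tag{8}$$

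Set $p^\nu(z)=\sum_{c=0}^JA_c^\nu[z^{\otimes c}]$.

**Lemma 2.** *Let $\nu$ and $\nu'$ be regular. Then*

$$\|A_c^\nu\|\le C,\qquad\|A_c^\nu-A_c^{\nu'}\|\le C\sum_{r=1}^k|M_r(\nu)-M_r(\nu')|. \tag{9}$$

*For every unit tensor $U$,*

$$\big\|\langle U,z^{\otimes k}-p^\nu(z)\rangle\big\|_{L^4(\nu)}\le C\sum_{c=J+1}^k\rho^{c/2}\,|M_{k-c}(\nu)|. \tag{10}$$

*If $k$ is even and $\nu$ is any measure invariant under $z\mapsto-z$, then $A_c^\nu=0$ for odd $c$.*

*Proof.* Unroll (8). Each $A_c^\nu$ is a linear combination of compositions of the maps $V\mapsto\mathrm{Sym}(M_r\otimes V)$. The coefficients do not depend on $d$, and in each composition the orders $r$ sum to $k-c$. Each such map is linear in $M_r$ and has norm at most $|M_r|$. Lemma 1 now gives (9). If $k-c$ is odd, every composition contains an odd moment, which proves the last claim.

For (10), let $f(z)=\langle U,z^{\otimes k}-p^\nu(z)\rangle$. For any direction $w$ and $e\ge c$,

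$$\frac1{c!}\,\partial_w^c\,z^{\otimes e}=\binom ec\mathrm{Sym}\big(z^{\otimes(e-c)}\otimes w^{\otimes c}\big).$$

Hence (8) with $V=w^{\otimes c}$ says that $\mathbb E_\nu\partial_w^cf=0$ for $c\le J$. The tensor $\mathbb E_\nu\nabla^cf$ is symmetric, so it vanishes for these $c$.

For $c>J$, the polynomial $p^\nu$ contributes nothing to $\nabla^cf$. Therefore $|\mathbb E_\nu\nabla^cf|\le k!\,|M_{k-c}|$.

Finally, apply (7) with $q=4$ to $f,\nabla f,\dots,\nabla^{k-1}f$ in turn. Since $\nabla^kf$ is constant,

$$\|f\|_4\le C\sum_{c=0}^k\rho^{c/2}\,|\mathbb E_\nu\nabla^cf|.$$

This proves (10). ∎

### B.3 The Side Information

Let $\mathcal C=\{2,4,\dots,J\}$ if $k$ is even, and $\mathcal C=\{1,2,\dots,J\}$ if $k$ is odd. Put

$$g(z)=(z^{\otimes c})_{c\in\mathcal C}.$$

The norm $|g(z)|$ is constant on the sphere, and $|g(z)|^2\le k\,d^{J/2}$.

Let $z$ have the uniform law $\nu_0$. Let $B_1,\dots,B_N$ be independent standard Brownian motions in the space containing $g(z)$, independent of $z$. Define

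$$Y_i(\tau)=\frac{\tau}{\sqrt N}\,g(z)+B_i(\tau),\qquad Y(\tau)=\frac1{\sqrt N}\sum_iY_i(\tau)=\tau g(z)+B(\tau),$$

where $B$ is again a standard Brownian motion. The posterior of $z$ given all the $Y_i$ up to time $\tau$ is

$$\nu_\tau(dz)\propto e^{\langle Y(\tau),g(z)\rangle}\,\nu_0(dz).$$

For even $k$, this measure is invariant under $z\mapsto-z$. By Lemma 2, for either parity of $k$ we may write

$$p^{\nu_\tau}(z)=a(\tau)+A(\tau)g(z),$$

where $a(\tau)$ is a tensor and $A(\tau)$ is a linear map.

We use two standard facts from filtering theory [LS01]. First, the innovations

$$\tilde B_i(\tau)=Y_i(\tau)-\frac1{\sqrt N}\int_0^\tau\mathbb E_{\nu_x}g\;dx$$

are independent standard Brownian motions in the filtration generated by $Y_1,\dots,Y_N$. Second, with $\tilde B=N^{-1/2}\sum_i\tilde B_i$, every bounded $F$ satisfies

$$d\,\mathbb E_{\nu_\tau}F=\mathrm{Cov}_{\nu_\tau}(F,g)\,d\tilde B(\tau). \tag{11}$$

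**Lemma 3.** *Let $\tau_*=o(d^{1-J/2})$. There is a stopping time $\zeta$ with $\mathbb P(\zeta\le\tau_*)=o(1)$ such that $\nu_\tau$ is regular for all $\tau\le\zeta$. Moreover, for $r\le k$ and $\tau\le\tau'$,*

$$\mathbb E\,\big|M_r(\nu_{\tau'\wedge\zeta})-M_r(\nu_{\tau\wedge\zeta})\big|^2\le C(\tau'-\tau). \tag{12}$$

*Proof.* Let $\zeta$ be the first time at which

$$\sup_z|\langle Y(\tau),g(z)\rangle|\ge\frac d{4k^2}\qquad\text{or}\qquad|M_1(\nu_\tau)|\ge1.$$

*Regularity.* For $\tau\le\zeta$, consider $\mathcal H(v)=\langle Y(\tau),g(d^{1/4}v)\rangle$ on the unit sphere. On each great circle, $\mathcal H$ is a trigonometric polynomial of degree at most $k$. Bernstein's inequality bounds its second derivative by $k^2\sup|\mathcal H|\le d/4$.

The unit sphere has Ricci curvature $d-2$, so $\mathrm{Ric}-\mathrm{Hess}\,\mathcal H\succeq d/2$ for $d\ge8$. By the Bakry–Émery criterion [BGL14], the measure proportional to $e^{\mathcal H}$ has Poincaré constant at most $2/d$. Rescaling to radius $d^{1/4}$ gives the constant $2\rho$. The spherical gradient is no longer than the Euclidean gradient, so $\nu_\tau$ is regular.

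*Increments.* For $\tau\le\zeta$ and $r,c\le k$, Lemma 1 gives

$$|\mathrm{Cov}_{\nu_\tau}(z^{\otimes r},z^{\otimes c})|=|M_{r+c}-M_r\otimes M_c|\le C.$$

Now (12) follows from (11) and the Itô isometry.

*Stopping probability.* Since $M_1(\nu_0)=0$, (12) and Markov's inequality show that the second condition triggers $\zeta$ by time $\tau_*$ with probability at most $C\tau_*=o(1)$.

For the first condition, we use the standard net bound

$$\mathbb E\sup_{|u|=1}|\langle G,u^{\otimes c}\rangle|\le C\sqrt d \tag{13}$$

for a standard Gaussian tensor $G$ of order $c\le k$. It gives

$$\mathbb E\sup_z|\langle B(\tau_*),g(z)\rangle|\le C\sqrt{\tau_*d^{J/2+1}}=o(d).$$

By Doob's maximal inequality, the supremum over $\tau\le\tau_*$ is also $o(d)$ in probability. The drift contributes at most $\tau_*|g|^2=o(d)$. ∎

### B.4 The Coupling

Let $C_0\ge1$ be a constant that bounds $\|A(\tau)\|$ whenever $\nu_\tau$ is regular. Set

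$$R=\lceil(k+1)\log_2d\rceil,\qquad\delta_t=2R\,\theta\,C_0^2\,2^{1-t},\qquad\tau_t=\delta_1+\dots+\delta_t,$$

with $\tau_0=0$. By (6), $\tau_R=O(R\theta)=o(d^{1-J/2})$. Thus Lemma 3 applies with $\tau_*=\tau_R$.

Define the corrections

$$D_1=A(0),\qquad D_t=A(\tau_{t-1})-A(\tau_{t-2})\quad(2\le t\le R+1).$$

Let $\bar D_t=D_t$ if $\|D_t\|^2\le C_0^22^{1-t}$, and $\bar D_t=0$ otherwise. For $t\le R$, put

$$E_t=\sqrt{\theta/\delta_t}\;\bar D_t,\qquad F_t=\Big(\frac1{2R}I-E_tE_t^\top\Big)^{1/2}.$$

The square root exists because $\|E_t\|^2\le1/(2R)$. Both maps are determined by the side information up to time $\tau_{t-1}$.

Let $G'_{i,t}$ and $G_i$ be standard Gaussian order-$k$ tensors, independent of each other and of everything above. Let $\mathcal F$ be generated by the $G'_{i,t}$ and by the $Y_i$ up to time $\tau_R$. Define

$$S_i=\sum_{t=1}^R\left(E_t\,\frac{Y_i(\tau_t)-Y_i(\tau_{t-1})}{\sqrt{\delta_t}}+F_tG'_{i,t}\right)+\sqrt{\theta/N}\;a(\tau_R),$$

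$$\xi=\sqrt{2\theta/N}\,\Big(z^{\otimes k}-a(\tau_R)-\sum_{t=1}^R\bar D_t\,g(z)\Big),$$

and $X_i=S_i+(\xi+G_i)/\sqrt2$. We verify Proposition 2 in four steps.

**Step 1: The data have law (2).** Substituting the definition of $Y_i$, the $t$-th summand of $S_i$ equals $\sqrt{\theta/N}\,\bar D_tg(z)+Z_{i,t}$, where

$$Z_{i,t}=E_t\,\frac{B_i(\tau_t)-B_i(\tau_{t-1})}{\sqrt{\delta_t}}+F_tG'_{i,t}.$$

Condition on $z$ and on all variables from the rounds before $t$. Then $Z_{1,t},\dots,Z_{N,t}$ are independent centered Gaussians with covariance $E_tE_t^\top+F_t^2=I/(2R)$. This law does not depend on the conditioning. Hence all the $Z_{i,t}$ are independent of one another and of $z$.

The terms involving $\bar D_t$ and $a(\tau_R)$ cancel, leaving

$$X_i=\sqrt{\theta/N}\,z^{\otimes k}+\sum_{t=1}^RZ_{i,t}+\frac{G_i}{\sqrt2}.$$

The noise has covariance $I$, so this is exactly model (2).

**Step 2: The good event.** Let $\mathcal E\in\mathcal F$ be the event on which:

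1. $\zeta>\tau_R$;
2. $\|D_t\|^2\le C_0^22^{1-t}$ for all $t\le R+1$;
3. if $j\ge2$, then $|M_r(\nu_{\tau_R})|^2\le\rho$ for every odd $r\le k$.

Condition 1 fails with probability $o(1)$ by Lemma 3.

Condition 2 holds for $t=1$ by the choice of $C_0$. For $t\ge2$, (9) and (12) give

$$\mathbb E\big[\|D_t\|^2\,\mathbf 1_{\{\zeta>\tau_R\}}\big]\le C\delta_{t-1}\le CR\theta\,2^{1-t}.$$

By Markov's inequality and a union bound, the probability that condition 1 holds and condition 2 fails is at most $CR^2\theta$. This is $o(1)$ by (6).

Condition 3 holds by symmetry when $k$ is even. If $k$ is odd and $j\ge3$, then $\tau_R=o(d^{1-j/2})=o(\rho)$. The odd moments of $\nu_0$ vanish, so (12) and Markov's inequality show that condition 3 holds with probability $1-o(1)$.

Therefore $\mathbb P(\mathcal E)=1-o(1)$.

**Step 3: Properties (b), (c) and (d).** Given $\mathcal F$, the law of $z$ is $\nu=\nu_{\tau_R}$, which is regular on $\mathcal E$. On this event the corrections telescope, so

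$$\xi=\sqrt{2\theta/N}\,\big(z^{\otimes k}-p^\nu(z)+D_{R+1}g(z)\big).$$

By the choice of $R$,

$$|D_{R+1}g(z)|^2\le Cd^{-k-1}d^{k/2}\le C\rho^{j+2}. \tag{14}$$

Also $|p^\nu(z)|\le Cd^{k/4}$ by (9), and $\theta/N=\lambda^2d^{-k/2}$. This proves (b).

Next, the right side of (10) is at most $C\rho^{(j+2)/2}$. For the terms with $c\ge j+2$, this follows from Lemma 1. The only other possible term is $c=j+1$, which occurs only if $j\ge2$. In that term $k-c$ is odd, so condition 3 gives $|M_{k-c}|\le\sqrt\rho$.

Combining this bound with (14),

$$\|\langle U,\xi\rangle\|_{L^4(\nu)}^2\le C\,\frac\theta N\,\rho^{j+2}=C\lambda^2d^{-(k+j+2)/2},$$

which is (c). Property (d) follows from

$$\mathbb E_\nu\langle u,v\rangle^2=\rho\,\mathbb E_\nu\langle u,z\rangle^2\le\rho\,(2\rho+|M_1|^2)\le3\epsilon_j.$$

**Step 4: Property (a).** Express the increments of $Y_i$ through the innovations. This gives $S_i=S_i^0+\sqrt{\theta/N}\,\kappa$, where

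$$S_i^0=\sum_{t=1}^R\left(E_t\,\frac{\tilde B_i(\tau_t)-\tilde B_i(\tau_{t-1})}{\sqrt{\delta_t}}+F_tG'_{i,t}\right),$$

$$\kappa=a(\tau_R)+\sum_{t=1}^R\frac{\bar D_t}{\delta_t}\int_{\tau_{t-1}}^{\tau_t}\mathbb E_{\nu_\tau}g\;d\tau.$$

Repeat the argument of Step 1 in the filtration generated by the $Y_i$ and the $G'_{i,t}$. It shows that the $S_i^0$ are independent $\mathcal N(0,I/2)$ tensors. Thus $(S_i^0+G_i/\sqrt2)_{i\le N}$ is pure noise.

On $\mathcal E$ we have $|\mathbb E_{\nu_\tau}g|\le C$ for $\tau\le\tau_R$, as well as $|a(\tau_R)|\le C$ and $\sum_t\|\bar D_t\|\le C$. Hence $|\kappa|\le C$.

Given $\mathcal F$, the collections $(S_i+G_i/\sqrt2)_i$ and $(S_i^0+G_i/\sqrt2)_i$ are Gaussian with covariance $I/2$. On $\mathcal E$, their means differ in norm by $\sqrt\theta\,|\kappa|=o(1)$. This proves (a). ∎

## Appendix C. Proof of Theorem 2

Contract the first $k-j$ indices of $X_i$ in pairs. The result is $\lambda v^{\otimes j}$ plus a tensor of independent Gaussians of variance $d^{(k-j)/2}$. Sum these tensors over each half of the data and normalize. This gives

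$$Z_a=\sqrt{n'}\,v^{\otimes j}+G_a,\qquad a=1,2,$$

where $G_1,G_2$ are independent standard Gaussian tensors and $n'=\lfloor N/2\rfloor\lambda^2d^{-(k-j)/2}$. By hypothesis, $n'\ell^{j-1}/d^j\to\infty$.

Use the shared randomness to choose a uniformly random $\ell$-dimensional subspace $V$. With probability $1-o(1)$, the projection $v_V$ satisfies $|v_V|^2\ge\ell/(2d)$.

During the first half of the pass, accumulate the restriction of $Z_1$ to $V$. Choose a unit vector $u\in V$ that maximizes $|\langle Z_1,u^{\otimes j}\rangle|$. By (13) in dimension $\ell$, the noise in this objective is uniformly $O(\sqrt\ell)$ in probability. The signal satisfies $n'|v_V|^{2j}/\ell\to\infty$. Hence $\langle u,v\rangle^2\ge\ell/(4d)$ with probability $1-o(1)$.

During the second half, accumulate the contraction of $Z_2$ with $u^{\otimes(j-1)}$. Given $u$, this vector equals

$$\sqrt{n'}\,\langle u,v\rangle^{j-1}v+G,\qquad G\sim\mathcal N(0,I_d).$$

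Since $n'\langle u,v\rangle^{2(j-1)}/d\to\infty$ in probability, its direction is a consistent estimate.

The algorithm stores $O(\ell^j+d)$ numbers, all polynomially bounded with high probability. Rounding each update to $O(\log d)$ bits makes the total error smaller than any prescribed inverse polynomial. The argument above tolerates such an error. ∎

## Appendix D. Proof of Theorem 3

Constants in this appendix may also depend on $K_0$. We use the following central limit theorem.

**Fact 2** ([Bon20, Theorem 1]). *Let $y_1,\dots,y_m\in\mathbb R^D$ be i.i.d., with mean zero, identity covariance and finite fourth moment. Then $m^{-1/2}\sum_ly_l$ can be coupled with a standard Gaussian vector so that their difference has $L^2$ norm at most*

$$14\,D^{1/4}\,\big|\mathbb E[y_1y_1^\top|y_1|^2]\big|^{1/2}/\sqrt m.$$

Let $\mathbf H(x)$ be the symmetric Hermite tensor, characterized by $\langle\mathbf H(x),u^{\otimes k}\rangle=H_k(\langle x,u\rangle)$ for unit vectors $u$. For standard Gaussian $x$, it is centered and has identity covariance on the space of symmetric tensors. Hypercontractivity gives $\mathbb E|\mathbf H(x)|^4\le Cd^{2k}$.

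Put $m=\lfloor1/\lambda\rfloor$ and $\delta=m\lambda^2\le\lambda$. For a block $\mathbf x=(x_1,\dots,x_m)$ of independent standard Gaussian vectors, let

$$S=\varsigma\,m^{-1/2}\sum_{l=1}^m\mathbf H(x_l).$$

Fact 2 couples $\mathbf x$ with a standard Gaussian element $G$ of the space of symmetric tensors so that $\|S-G\|_2^2\le Cd^{5k/2}\lambda$.

Given a Tensor PCA sample $X=\sqrt\delta\,v^{\otimes k}+W$, draw $\mathbf x$ from its conditional law given $G=\mathrm{Sym}\,X$. This procedure does not use $v$, and it maps pure noise to pure noise. In the presence of the signal, the output has density

$$f(\mathbf x)=\mathbb E\big[e^{\sqrt\delta\langle G,v^{\otimes k}\rangle-\delta/2}\,\big|\,\mathbf x\big]$$

with respect to the standard Gaussian law. A true block of samples has density

$$f'(\mathbf x)=\prod_{l=1}^m\big(1+\varphi(\langle x_l,v\rangle)\big).$$

We compare both with $f_0=1+\sqrt\delta\,\langle S,v^{\otimes k}\rangle$. Expanding the exponential and using Jensen's inequality,

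$$\|f-f_0\|_2\le C\delta+\sqrt\delta\,\|S-G\|_2.$$

Expanding the product into orthogonal terms and using (4),

$$\|f'-f_0\|_2\le C\delta+K_0\sqrt\delta\,\lambda^{1/k}.$$

Pointwise, $(\sqrt f-\sqrt{f'})^2\le2(f-f')^2+\mathbf 1_{\{f<1/2\}}$. Also $\mathbb P(f<1/2)\le16\,\mathbb E(f-1)^4\le C\delta^2$. The squared Hellinger distance for one block is therefore at most

$$C\delta\,\big(d^{5k/2}\lambda+\lambda^{2/k}\big).$$

Take $\lceil N/m\rceil$ blocks. The corresponding Tensor PCA instance has effective sample size $\lceil N/m\rceil\delta\le2n=o(d^{k/2})$. Squared Hellinger distance is subadditive over independent blocks. Since $\lambda\le d^{-k^2}$ and $k\ge3$, the total distance is $o(1)$, uniformly in $v$.

Now let each machine convert its tensor into a block of vectors. The machines run the given algorithm and write its state at the end of each block in each pass. This is a randomized $sT$-bit protocol for Tensor PCA that satisfies (3). Its output law is within $o(1)$ of that of the algorithm on true samples. Theorem 1 gives both conclusions. ∎
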